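\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Singularities of the Laplacian flow]{Sharp curvature estimates and singularities with bounded scalar curvature for the Laplacian flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Laplacian flows of closed $G_2$-structures on a compact $7$-manifold which become singular in finite time while the torsion, or equivalently the scalar curvature, stays bounded. This answers a question of Lotay and Wei in the negative. In these flows a coassociative $4$-sphere shrinks to a point, and the blow-up limit is the Bryant--Salamon manifold.

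We also strengthen Li's local curvature estimate, replacing the uniform Ricci bound by a bound on $\int\sup|\Ric|\,dt$. The examples show that the exponential dependence on this integral is optimal, and that the supremum cannot be replaced by any $L^p$ norm with $p<\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a $7$-manifold. Bryant's Laplacian flow \cite{Br} is the equation
\begin{equation}\label{flow}
\partial_t\varphi_t=\Delta_{\varphi_t}\varphi_t,\qquad d\varphi_t=0,
\end{equation}
for a family of closed $G_2$-structures. If $M$ is compact, each initial structure determines a unique solution on a maximal interval $[0,T_{\max})$, by Bryant and Xu \cite{BX}. This paper is about which curvature bounds prevent $T_{\max}$ from being finite.

\subsection{Notation and conventions}
The Hodge Laplacian is $\Delta=dd^*+d^*d$, and $\blacktriangle=g^{ij}\nabla_i\nabla_j$. We write $\Rm$, $\Ric$, $R$ for the curvatures of the induced metric and $\bT$ for the torsion. For closed structures $R=-|\bT|^2$. The symbol $A*B$ denotes a linear combination of contractions, which may involve the $G_2$-structure. We write $A\lesssim B$ for $A\le CB$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.

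\subsection{Main results}
The known criteria are as follows.

\begin{theorem}\label{known}
Suppose that $M$ is compact and $T=T_{\max}<\infty$.
\begin{itemize}
\item[(a)] {\bf (Lotay--Wei \cite{LW})} Both $\Rm$ and $\Ric$ are unbounded on $M\times[0,T)$.
\item[(b)] {\bf (Chen \cite{Ch})} We have $\int_0^T\sup_M|\Ric|\,dt=\infty$. If $R$ is bounded, then
\[
\limsup_{t\to T}\,(T-t)\sup_M|\Ric|>0,\qquad \limsup_{t\to T}\,(T-t)^2\sup_{M\times[0,t]}|\Rm|>0 .
\]
\end{itemize}
\end{theorem}

Li \cite{Li} adapted the method of Kotschwar, Munteanu and Wang \cite{KMW} to make the Ricci criterion local and effective: if $|\Ric|\le K$ on $B_{g_0}(x_0,A/\sqrt K)\times[0,T]$, then $|\Rm|(x_0,T)$ is bounded in terms of $K$, $T$, $A$ and the initial curvature on the ball. Dwivedi and Suan \cite{DS} extended this to a larger class of flows. Our first result needs only an integral in time and has an explicit constant.

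\begin{theorem}\label{local}
There is an absolute constant $C$ with the following property. Let $\varphi_t$, $t\in[0,T]$, solve \eqref{flow} on a $7$-manifold, and let $B=B_{g_0}(x_0,r)$ have compact closure. Put
\[
\Lambda=\sup_B|\Rm|(\cdot,0),\qquad I=\int_0^T\sup_B|\Ric|(\cdot,t)\,dt .
\]
Then $|\Rm|(x_0,T)\le Ce^{CI}(\Lambda+r^{-2})$.
\end{theorem}

Lotay and Wei asked whether the Ricci curvature can be replaced by the scalar curvature: does the flow on a compact manifold exist as long as its torsion is bounded? See \cite{LW}, and also \cite[\S1.2]{Li}. Fine and Yao \cite{FY} proved this for flows coming from hypersymplectic $4$-manifolds. For general flows with bounded torsion, Chen \cite{Ch} proved noncollapsing, and He and Yan \cite{HY} proved pseudolocality. Our main result shows that the answer is no.

\begin{theorem}\label{main}
Let $(M,\bar\varphi)$ be a compact $7$-manifold with a closed $G_2$-structure which contains a coassociative submanifold diffeomorphic to $S^4$. Such manifolds exist (Proposition~\ref{example}). For each integer $j\ge1$ there is a smooth solution $\varphi_t\in[\bar\varphi]$ of \eqref{flow} on $M\times[0,T)$, with $T<\infty$, such that:
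\begin{itemize}
\item[(a)] $\sup_{M\times[0,T)}|R|=\sup_{M\times[0,T)}|\bT|^2<\infty$;
\item[(b)] $C^{-1}(T-t)^{-2j}\le\sup_M|\Rm|\le C(T-t)^{-2j}$ for $t$ near $T$, so that $T=T_{\max}$;
\item[(c)] $\sup_M|\Ric|\le C(T-t)^{-1}$, and $\sup_t\int_M|\Ric|^p\,dV_t<\infty$ for $1\le p<7j$;
\item[(d)] for suitable points $x_t$, the pointed manifolds $(M,(T-t)^{-3j}\varphi_t,x_t)$ converge smoothly, as $t\to T$, to the Bryant--Salamon structure on $\Lambda^2_+S^4$.
\end{itemize}
\end{theorem}

The case $j=1$ attains both rates in Theorem~\ref{known}(b). The two theorems together determine which mixed norms of the Ricci tensor control the flow.

\begin{corollary}
Let $1\le p,q\le\infty$. Finiteness of $\|\Ric\|_{L^q([0,T);L^p(M))}$, with $T<\infty$, forces every compact solution of \eqref{flow} to extend past $T$ if and only if $p=\infty$. Moreover, the factor $e^{CI}$ in Theorem~\ref{local} cannot be replaced by a nondecreasing function of the form $e^{o(I)}$.
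\end{corollary}

\begin{proof}
For $p=\infty$ use Theorem~\ref{known}(b). For $p<\infty$ use Theorem~\ref{main} with $7j>p$. In those examples $\int_0^t\sup|\Ric|\le C+C|\log(T-t)|$, while the curvature grows like a power of $(T-t)^{-1}$.
\end{proof}

For the Ricci flow, the analogous conjecture was recently disproved in sufficiently high dimensions \cite{OA}, using Stolarski's doubly warped solutions \cite{St1}. For the mean curvature flow, Stolarski \cite{St2} showed that some of Vel\'azquez's singular solutions \cite{Ve} have bounded mean curvature. Our picture of a stationary bubble inside a cone, driven by a caloric polynomial, comes from \cite{Ve,St1}. The proof of the linear estimate by blow-up and Liouville theorems follows a scheme used by Brendle and Kapouleas \cite{BK}. Complete noncompact shrinking solitons of \eqref{flow} on $\Lambda^2_+S^4$ were found by Haskins and Nordstr\"om \cite{HN}, but we know of no earlier finite-time singularity on a compact manifold.

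Our flows have no imposed symmetry. The key observation is that, when the equation is written for a $2$-form potential, the scale of the bubble is the value at the origin of a solution of the heat equation on $\mathbb R^3$. In this formulation the linearized operator on the bubble has no kernel in the relevant weighted space. The initial data are tuned by finitely many parameters, and we make no claim that the singularities are stable.

Section~\ref{s2} contains the $G_2$-geometry that we need. Theorem~\ref{local} is proved in Section~\ref{s3} and Theorem~\ref{main} in Section~\ref{s4}. These two proofs are independent.

\section{Basic theory of closed $G_2$-structures}\label{s2}

We use the conventions of \cite{Br}. Thus $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$, where $\Lambda^2_7=\{V\lrcorner\varphi\}$, and $\beta\mapsto*(\varphi\wedge\beta)$ has eigenvalues $2$ and $-1$ on the two summands. Put $\psi=*\varphi$ and $\tau(\varphi)=d^*_\varphi\varphi$. If $\varphi$ is closed, then
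\[
\tau=-2\bT\in\Lambda^2_{14},\qquad d\psi=\tau\wedge\varphi,\qquad \Delta\varphi=d\tau,
\]
and by \cite{Br,LW}
\begin{equation}\label{basic}
|\Ric|\lesssim|\nabla\tau|+|\tau|^2\lesssim|\Rm| .
\end{equation}

\subsection{Linearization of the torsion}
The following is the gauge of \cite{BX}, written at the level of $2$-forms.

\begin{lemma}\label{lin}
Let $\Phi$ be a closed $G_2$-structure. Decompose a $3$-form as $\eta=f\Phi+*(\alpha\wedge\Phi)+\pi_{27}\eta$, and define a vector field $V_1(\eta)$ by $V_1\lrcorner\Phi=\frac73\nabla f\lrcorner\Phi+6\pi_7d\alpha$. Then
\[
D\tau_\Phi(\eta)+V_1\lrcorner\Phi-2d\alpha=-d^*\eta+\tau(\Phi)*\eta .
\]
\end{lemma}

\begin{proof}
We have $\tau=-*d\psi$, and the derivative of $\varphi\mapsto\psi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$; see \cite{Br}. Hence
\[
D\tau_\Phi(\eta)=d^*\big(-\eta+\tfrac73f\Phi+2*(\alpha\wedge\Phi)\big)+\tau*\eta .
\]
Now use $d^*(f\Phi)=f\tau-\nabla f\lrcorner\Phi$ and $d^*{*}(\alpha\wedge\Phi)=-*(d\alpha\wedge\Phi)=d\alpha-3\pi_7d\alpha$.
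\end{proof}

\subsection{Invariant structures on $\Lambda^2_+S^4$}
Let $N=\Lambda^2_+S^4$ over the round sphere. Let $y$ be the fibre norm and put $r=y^{1/3}$. The complement of the zero section is $\cC=(0,\infty)\times\Sigma$, where $\Sigma=\mathbb{CP}^3$ is the twistor space. We recall the following from \cite{BS,CS,HN}. The nearly K\"ahler structure $(\omega,\Omega)$ of $\Sigma$ has $\Ric=5g$. Its $2$-form splits into vertical and horizontal parts, $\omega=\omega_V+\omega_H$. These span the $\mathrm{Sp}(2)$-invariant $2$-forms, and
\[
d\omega_V=\re\Omega,\qquad d\omega_H=2\re\Omega,\qquad d\im\Omega=-2\omega^2 .
\]
The forms $y\omega_H$ and $y^3\omega_V$ extend smoothly to $N$. The first is a multiple of the tautological form, and the second is a multiple of the vertical volume form contracted with the Euler field.

The form $\sigma=\omega_H-2\omega_V$ is closed. For a function $w(r)$ put $q=w'/r^2$ and
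\[
\varphi[w]=d\big(\tfrac13r^3\omega+w\sigma\big)=r^2dr\wedge\big((1-2q)\omega_V+(1+q)\omega_H\big)+r^3\re\Omega .
\]
This is a closed $G_2$-structure when $-1<q<\frac12$. The torsion-free cone is $\varphi_\cC=\varphi[0]$, and $|\sigma|$ is a constant multiple of $r^{-2}$ in its metric.

\begin{lemma}\label{scalar}
We have $\tau(\varphi[w])=\pi_{14}(\cF(w)\sigma)$, where
\[
\cF(w)=(1-2q)\,r^{-2}\big(r^4G(q)\big)',\qquad G(q)=q(1+q)^{-1/3}(1-2q)^{-2/3}.
\]
\end{lemma}

\begin{proof}
Define $n,u,v>0$ by $nu=r^2(1-2q)$, $nv=r^2(1+q)$ and $uv^2=r^6$. Then $\psi=\frac12(u\omega_V+v\omega_H)^2-nr^3dr\wedge\im\Omega$, so
\[
d\psi=dr\wedge\Big[\big((uv)'-4nr^3\big)\omega_V\wedge\omega_H+\tfrac12\big((v^2)'-4nr^3\big)\omega_H^2\Big].
\]
By invariance $\tau=\tau_V\omega_V+\tau_H\omega_H$, and being of type $14$ means $\tau_V/u+2\tau_H/v=0$. Comparing coefficients in $d\psi=\tau\wedge\varphi$ gives $3r^2\tau_H=(v^2-uv)'$, and $v^2-uv=3r^4G(q)$. Finally, $\pi_7\sigma$ is a multiple of $u\omega_V+v\omega_H$, from which one finds that the $\omega_H$-coefficient of $\pi_{14}\sigma$ is $(1-2q)^{-1}$.
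\end{proof}

Note that $G'=G/\big(q(1+q)(1-2q)\big)>0$, and that the linearization of $\cF$ at $w=0$ is $\Delta_3:=\partial_r^2+\frac2r\partial_r$. Define $q_0(r)\in(0,\frac12)$ by $3r^4G(q_0)=1$, that is,
\[
y^2=(1-2q_0)(1+q_0)^{1/2}(3q_0)^{-3/2}.
\]
Near $y=0$, the function $1-2q_0$ is $y^2$ times a positive smooth function of $y^2$. Near infinity, $q_0$ is analytic in $r^{-4}$ with leading term $\frac13r^{-4}$. Put
\[
W_0(r)=\int_0^rx^2q_0(x)\,dx,\qquad c_0=W_0(\infty)>0,\qquad Z=3W_0-rW_0' .
\]

Call a function \emph{regular} if near $y=0$ it is $y^3$ times a smooth function of $y^2$. If $f$ is regular, then $f\sigma$ is smooth on $N$. If $w-y/6$ is regular, then $\frac13r^3\omega+w\sigma$ is smooth on $N$. The functions $W_0-y/6$ and $Z$ are regular. The forms
\[
\varphi^\lambda=\varphi[\lambda^3W_0(r/\lambda)],\qquad\lambda>0,
\]
are the complete, nonflat, torsion-free structures of Bryant and Salamon \cite{BS}. They are rescalings of one another, and the zero section is coassociative.

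\begin{lemma}\label{W1}
There is a regular function $W_1$ with $D\cF_{W_0}(W_1)=Z$ such that, for $r\ge1$,
\[
W_0=c_0-\frac1{3r}+r^{-5}f_0(1/r),\qquad W_1=\frac{c_0}2r^2-\frac23r+r^{-1}f_1(1/r),
\]
where $f_0,f_1$ are smooth on $[0,1]$.
\end{lemma}

\begin{proof}
The expansion of $W_0$ follows from that of $q_0$. We have $D\cF_{W_0}(W)=(1-2q_0)r^{-2}(r^2G'(q_0)W')'$. So we may take $W_1(0)=0$ and
\[
W_1'=3r^2q_0(1+q_0)(1-2q_0)\int_0^r\frac{x^2Z}{1-2q_0}\,dx .
\]
The integral is a smooth function of $y^2$ near $0$, so $W_1$ is regular. Near infinity the integrand is $3c_0x^2-\frac43x+\cdots$, and its Laurent series contains only the powers $x^{2-4i}$ and $x^{1-4i}$, $i\ge0$. Thus $W_1'$ is a Laurent series $c_0r-\frac23+O(r^{-2})$. This gives the stated expansion up to an additive constant. By scale invariance $D\cF_{W_0}(Z)=0$, and $Z(\infty)=3c_0$, so we remove the constant by adding a multiple of $Z$.
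\end{proof}

\subsection{Coassociative four-spheres}
A $4$-dimensional submanifold is coassociative if $\varphi$ pulls back to zero on it. The K3 surface and the involutions below are those of Joyce and Karigiannis \cite[\S7]{JK}. We let them act linearly on the torus.

\begin{proposition}\label{example}
There is a compact $7$-manifold with a closed $G_2$-structure which contains a coassociative $S^4$.
\end{proposition}

\begin{proof}
Let $Y$ be the K3 surface $z^2=u_0^6+u_1^6+u_2^6$, a double cover of $\mathbb{CP}^2$. Let $\iota_1$ be the covering involution and $\iota_2$ complex conjugation. Then $\iota_3=\iota_1\iota_2$ has no fixed points, since the sextic is positive on nonzero real vectors. The Ricci-flat K\"ahler metric in the pullback of the hyperplane class is invariant under $\Gamma=\langle\iota_1,\iota_2\rangle$. Its hyperk\"ahler triple can be chosen with $\iota_i^*\omega_i=\omega_i$ and $\iota_i^*\omega_k=-\omega_k$ for $k\ne i$. Let $\Gamma$ act on the coordinates of $T^3$ by the same signs. It preserves the $G_2$-structure
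\[
\varphi=\textstyle\sum_idx_i\wedge\omega_i-dx_1\wedge dx_2\wedge dx_3
\]
on $T^3\times Y$. The fixed sets of $\iota_1$ and $\iota_2$ are disjoint, so we can resolve them separately.

Fix $i\in\{1,2\}$ and give $Y$ the complex structure belonging to $\omega_i$. Then $\varphi=dx_i\wedge\kappa+\re\Omega'$ on $S^1\times(T^2\times Y)$, where $\kappa$ is a K\"ahler form and $\Omega'$ is a holomorphic volume form. The quotient $(T^2\times Y)/\iota_i$ has transverse $A_1$ singularities along smooth curves. Blowing these up gives a crepant resolution, to which $\Omega'$ extends as a volume form. Let $D$ be the exceptional divisor.

There is a K\"ahler form $\tilde\kappa$ on the resolution which equals $\kappa$ outside a small neighbourhood of $D$. Indeed, $\kappa$ pulls back to a closed current with continuous local potentials. The quotient embeds locally in $\mathbb C^4$ by invariant polynomials. So this current locally dominates a smooth semipositive form which degenerates only along the exceptional lines. Add a small multiple of a curvature form of $\mathcal O(-D)$ which is supported near $D$ and positive on these lines. The result is a strictly positive current with continuous potentials, and Richberg's regularization theorem \cite{Ri} smooths it near $D$.

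By averaging we may assume $\iota_3^*\tilde\kappa=-\tilde\kappa$. The form $dx_i\wedge\tilde\kappa+\re\Omega'$ is closed and $\iota_3$-invariant. It is a $G_2$-structure, as one sees by rescaling $dx_i$ and $\tilde\kappa$ inversely at each point. Since $\iota_3$ acts freely near $S^1\times D$, we obtain a closed $G_2$-structure on a compact smooth resolution $M$ of $(T^3\times Y)/\Gamma$.

Let $X\subset M$ be the proper transform of $(\{0\}\times Y)/\Gamma$. Near the $i$th exceptional set it is locally the smooth complex surface $Y/\iota_i$ in the slice $x_i=0$. Hence $X$ is smooth and coassociative. It is the quotient of $Y/\iota_1=\mathbb{CP}^2$ by complex conjugation, with the standard smooth structure. This quotient is diffeomorphic to $S^4$ \cite{Ku,AB}.
\end{proof}

\begin{lemma}\label{conifold}
Let $X\cong S^4$ be coassociative in $(M,\bar\varphi)$, where $\bar\varphi$ is closed. Then a neighbourhood of $X$ can be identified with $\{r<r_1\}\subset N$, and there is a closed $G_2$-structure $\varphi_*$ on $M\setminus X$, such that the following hold.
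\begin{itemize}
\item[(a)] $\varphi_*=\varphi_\cC$ on $\{0<r<r_1\}$.
\item[(b)] If $w(r)$ is supported in $[0,r_1)$ and $w-y/6$ is regular, then $\varphi_*+d(w\sigma)$ extends to a smooth form on $M$ in the class $[\bar\varphi]$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $v\mapsto(v\lrcorner\bar\varphi)|_{TX}$ identifies the normal bundle of $X$ with $\Lambda^2_+X$. Along $X$, the form $\bar\varphi$ is then given by a universal formula in the induced metric and orientation. The same holds for $\varphi^1$ along the zero section of $N$. Choose an oriented diffeomorphism between the two spheres, join the two metrics by a path, and identify the corresponding bundles $\Lambda^2_+$. This identifies a neighbourhood of $X$ with a neighbourhood of the zero section of $N$. It also gives a path of $3$-forms $\phi_u$, $u\in[0,1]$, from $\bar\varphi$ to $\varphi^1$, which are positive along $X$ and pull back to zero on $X$.

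Let $B_u$ be the image of $\phi_u$ under the radial homotopy operator. Then $B_u=O(y)$, and $dB_u=\phi_u$ at points of $X$. Also $dB_0=\bar\varphi$ and $dB_1=\varphi^1$. Choose $u(y)$ equal to $1$ near $0$ and to $0$ for $y\ge\epsilon$, with $|yu'|\le\epsilon$. The form $\varphi'=d(B_{u(y)})$ is $O(\epsilon)$-close to $\phi_{u(y)}$ on $\{y\le\epsilon\}$. For small $\epsilon$, it therefore extends by $\bar\varphi$ to a closed $G_2$-structure in $[\bar\varphi]$. It equals $\varphi^1$ on some set $\{r\le\delta\}$.

Now choose $w_*$ on $[0,\delta]$ which vanishes near $0$, equals $W_0$ near $\delta$, and satisfies $-1<w_*'/r^2<\frac12$. To do so, cut off $q_0$ very close to $r=0$, and restore the value of $\int r^2q_0\,dr$ by a small multiple of a fixed bump function. Let $\varphi_*=\varphi[w_*]$ for $r\le\delta$ and $\varphi_*=\varphi'$ elsewhere. Then (a) holds for small $r_1$. Part (b) holds because $(w_*+w-W_0)\sigma$ is smooth and compactly supported in $\{r<\delta\}$.
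\end{proof}

\section{Local curvature estimates}\label{s3}

We use three facts about \eqref{flow}. First, $\partial_tg=-2\Ric+\bT*\bT$, so $|\partial_tg|\lesssim|\Ric|$. Second, $u=|\Rm|^2+|\nabla\bT|^2$ is comparable to $|\Rm|^2$ and satisfies $(\partial_t-\blacktriangle)u\le Cu^{3/2}$ \cite{LW}. Third, a curvature bound on a parabolic ball bounds all derivatives of the curvature on a smaller ball at the final time \cite[Theorem 2.1]{Ch}. The idea that the curvature cannot grow much unless the metric changes by a definite amount is due, for the Ricci flow, to Wang \cite{Wa}.

\begin{lemma}\label{small}
There are absolute constants $\epsilon>0$ and $C_0\ge1$ such that, in the setting of Theorem~\ref{local}, $I\le\epsilon$ implies $|\Rm|(x_0,T)\le C_0(\Lambda+r^{-2})$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of flows with $I\to0$ and $|\Rm|(x_0,T)/(\Lambda+r^{-2})\to\infty$. Put $d(x)=r-d_{g_0}(x_0,x)$. Let $(x_n,t_n)$ maximize $|\Rm|/(\Lambda+d^{-2})$ on $B\times[0,T]$, and rescale so that $|\Rm|(x_n,t_n)=1$. Then $\Lambda\to0$ and $d(x_n)\to\infty$. On $B_{g_0}(x_n,d(x_n)/2)\times[0,t_n]$ we have $|\Rm|\le4$ and $g_t=(1+o(1))g_0$.

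On this region $(\partial_t-\blacktriangle)u\le C$. Take a nondecreasing function $h$ which vanishes on $[0,1]$ and has $h(2)$ larger than the bound for $u$. By Laplacian comparison, $(\partial_t-\blacktriangle)h(d_{g_t}(x_n,\cdot))\ge-C$ in the barrier sense. The maximum principle gives $1\le u(x_n,t_n)\le o(1)+Ct_n$. So $t_n$ is bounded below, and all derivatives of the curvature of $g_{t_n}$ are bounded near $x_n$.

Pull back $g_{t_n}$ and $g_0$ to a ball of fixed radius, using the exponential map of $g_{t_n}$ at $x_n$. Along a subsequence, the first metrics converge smoothly to a metric $g_\infty$ with $|\Rm|(0)=1$. The second metrics converge uniformly to $g_\infty$, and their curvatures tend to zero. Their volumes are bounded below, hence so are their injectivity radii at $0$ \cite{CGT}. A small $g_\infty$-ball about $0$ is therefore isometric to a Euclidean ball, a contradiction.
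\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Divide $[0,T]$ at times $0=t_0<\dots<t_n=T$, with $n\le1+I/\epsilon$, so that each piece contributes at most $\epsilon$ to $I$. Let $B_i=B_{g_0}(x_0,r-ir/(n+1))$ and $\Lambda_i=\sup_{B_i}|\Rm|(\cdot,t_i)$. The metrics $g_t$ are $e^{CI}$-equivalent on $B$. So the $g_{t_i}$-ball of radius $r'=e^{-CI}r/(2n+2)$ about any point of $B_{i+1}$ has compact closure in $B_i$. Lemma~\ref{small} gives $\Lambda_{i+1}\le C_0(\Lambda_i+r'^{-2})$. Hence $\Lambda_n\le C_0^n(\Lambda+nr'^{-2})$, which is the claim.
\end{proof}

\section{Singularities with bounded scalar curvature}\label{s4}

Fix $j\ge1$ and the data of Lemma~\ref{conifold}. Extend $r$ continuously to $M$, with $r\ge r_1$ outside the tube. The singular time will be $0$. For $t\in[-t_0,0)$, with $t_0$ small, put
\[
s=-t,\qquad\lambda=s^j,\qquad\rho=(r^2+s)^{1/2},\qquad\ell=r+\lambda .
\]
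Thus $\lambda$ is the size of the bubble, $\rho$ is the parabolic distance to the singularity, and $\ell$ is the local curvature scale. We use repeatedly that
\begin{equation}\label{scales}
\rho^{2j}\lesssim\ell\lesssim\rho .
\end{equation}
Constants do not depend on $t_0$. The proof has four steps.
\begin{itemize}
\item[{\bf(a)}] We build an approximate solution $\Phi(t)$ (Lemma~\ref{approx}).
\item[{\bf(b)}] We prove Liouville theorems for the heat equation on $2$-forms, on the cone and on the bubble (Lemmas~\ref{cone} and \ref{bubble}).
\item[{\bf(c)}] We invert the linearized operator in weighted spaces, allowing finitely many free parameters in the initial data (Proposition~\ref{linear}).
\item[{\bf(d)}] We correct $\Phi$ to an exact solution $\Phi+d\beta$ and estimate its curvature.
\end{itemize}

\subsection{The approximate solution}
For $i\ge0$ let
\[
P_i=\frac{c_0\,r^{2i}}{(2i+1)!}\,\partial_t^i(\lambda^3)-\frac{r^{2i-1}}{3\,(2i)!}\,\partial_t^i(\lambda^4),\qquad P=\sum_{i\ge2}P_i .
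\]
The sum is finite because $\lambda$ is a polynomial in $t$. Since $\Delta_3P_{i+1}=\partial_tP_i$, we have $\Delta_3P=\partial_t(P_1+P)$. For a small $r_0<r_1$ define
\begin{gather*}
w_0=\lambda^3W_0(r/\lambda),\qquad w_1=\lambda^4\dot\lambda\,W_1(r/\lambda),\\
w=\chi(r/r_0)\big[w_0+w_1+(1-\chi(r/\lambda))P\big],\\
\Phi=\varphi_*+d(w\sigma),\qquad\xi=(\partial_tw)\sigma .
\end{gather*}
By Lemma~\ref{conifold}, $\Phi$ is a smooth closed form on $M$ in the class $[\bar\varphi]$. The form $\xi$ is smooth and $\partial_t\Phi=d\xi$.

For a tensor $u$, we write $u=O(h)$ if $\ell^{i+2k}|\nabla^i\partial_t^ku|\le C_{ik}h$ for all $i,k\ge0$. Here we use the metric of $\varphi^\lambda$ on $\{r\le\lambda\}$ and that of $\varphi_*$ on $\{r\ge\lambda\}$. Once the next lemma is proved, we may equally use the metric of $\Phi$.

\begin{lemma}\label{approx}
If $r_0$ and then $t_0$ are small, $\Phi$ is a $G_2$-structure, and $\Phi-\varphi^\lambda=O(\rho^{6j-2}\ell^{-1})$ on $\{r\le r_0/2\}$. On all of $M$,
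\[
\xi,\ \tau(\Phi)=O(\rho^{6j-2}\ell^{-2}),\qquad E:=\tau(\Phi)-\pi_{14}\xi=O(\rho^{12j-4}\ell^{-3}).
\]
\end{lemma}

\begin{proof}
On $\{r\le r_0/2\}$, Lemma~\ref{scalar} gives $E=\pi_{14}\big((\cF(w)-\partial_tw)\sigma\big)$ wherever $\Phi$ is positive. By Lemma~\ref{W1},
\begin{equation}\label{inner}
\cF(w_0)=0,\qquad D\cF_{w_0}(w_1)=\lambda^2\dot\lambda\,Z(r/\lambda)=\partial_tw_0 .
\end{equation}

\emph{The region $r\le\lambda$.} Here $\rho^2\approx s$ and $\ell\approx\lambda$. Put $\varepsilon=\lambda\dot\lambda=-js^{2j-1}$ and rescale lengths by $\lambda^{-1}$. Then $\Phi$ and $\xi$ become polynomials in $\varepsilon$ whose coefficients are smooth forms on the compact set $\{r\le1\}\subset N$. Their values at $\varepsilon=0$ are $\varphi^1$ and $0$, and $P$ contributes only at order $\varepsilon^2$ and higher. So $\Phi$ is positive, and the rescaled $E$ is smooth in $\varepsilon$. By \eqref{inner} it vanishes to second order. Since $\lambda^2\partial_t\varepsilon$ is a constant multiple of $\varepsilon^2$, time derivatives preserve these orders. Thus $\Phi-\varphi^\lambda=O(|\varepsilon|)$, $\xi=O(|\varepsilon|/\lambda)$ and $E=O(\varepsilon^2/\lambda)$, as claimed.

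\emph{The region $\lambda\le r\le r_0/2$.} Here $\ell\approx r$ and $s=O(\rho^2)$, and smooth functions of $\lambda/r\in[0,1]$ are $O(1)$. From Lemma~\ref{W1} and \eqref{scales},
\[
w_1=O(r^2\rho^{6j-2}),\qquad P=O(r^4\rho^{6j-4}),\qquad\partial_tw=O(\rho^{6j-2}).
\]
This gives the estimate for $\xi$. It also shows that $q=w'/r^2$ differs from $q_0(r/\lambda)$ by $O(\rho^{6j-2}/r)$, which is $O(\rho^{4j-2})$. Hence $q$ stays in a compact subset of $(-1,\frac12)$, and the estimate for $\Phi$ holds. Since $\cF(w)$ is $r$ times a smooth function of $(q,rq')$, \eqref{inner} yields
\[
\cF(w)=\partial_tw_0+D\cF_{w_0}(P)+O(\rho^{12j-4}/r).
\]
The function $q_0(r/\lambda)$ is $(\lambda/r)^4$ times a smooth function of $\lambda/r$, and $(\lambda/r)^4=O(\rho^{6j}r^{-3})$. So $D\cF_{w_0}(P)=\Delta_3P+O(\rho^{12j-4}/r)$, and therefore
\[
\cF(w)-\partial_tw=\partial_t(P_1-w_1)+O(\rho^{12j-4}/r).
\]
The two leading terms of $W_1$ reproduce $P_1$ exactly, so $w_1-P_1=\lambda^5\dot\lambda\,r^{-1}f_1(\lambda/r)$. The time derivative of this is $s^{6j-2}r^{-1}$ times a smooth function of $\lambda/r$. This proves the estimate for $E$.

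\emph{The region $r\ge r_0/2$.} Here everything is smooth up to $t=0$. At $t=0$ we have $|w'/r^2|\lesssim r_0^{6j-3}$, so $\Phi$ is positive for small $r_0$ and $t_0$.

In all three regions, the estimate for $\tau(\Phi)$ follows from those for $\xi$ and $E$.
\end{proof}

\subsection{Two Liouville theorems}
From now on $\gamma=11/4$.

Write a $2$-form on the cone as $r\,dr\wedge\beta_1+r^2\beta_2$, where $\beta_k(r)\in\Omega^k(\Sigma)$. Its squared norm is $|\beta_1|^2+|\beta_2|^2$. In terms of the pair $(\beta_1,\beta_2)$, the Hodge Laplacian is $-\partial_r^2-\frac6r\partial_r+r^{-2}\mathcal A$, where
\[
\mathcal A(\beta_1,\beta_2)=(\Delta_\Sigma\beta_1-2d^*\beta_2,\ \Delta_\Sigma\beta_2-6\beta_2-2d\beta_1).
\]
The operator $\mathcal A$ is elliptic and self-adjoint. The quadratic form of $\mathcal A+6$ is
\[
\|d\beta_1\|^2+\|d^*\beta_1\|^2+\|d\beta_2\|^2+\|d^*\beta_2-2\beta_1\|^2+2\|\beta_1\|^2\ge0 .
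\]
So $\mathcal A$ has an orthonormal eigenbasis $e_k$ with eigenvalues $\mu_k(\mu_k+5)$, where $-2\le\mu_k\to\infty$. The forms
\[
K_{ki}(s)=\partial_s^i\big(s^{-7/2-\mu_k}r^{\mu_k}e^{-r^2/4s}\big)e_k,\qquad i\ge0,
\]
solve $(\partial_s+\Delta)K_{ki}=0$.

\begin{lemma}\label{cone}
Let $\beta$ solve $(\partial_t+\Delta)\beta=0$ on $\cC$ for an interval of negative times. Suppose that $|\nabla^i\beta|\le C\rho^br^{-\gamma-i}$ for $i\le2$ and some $b\ge0$. Then the moments $m_{ki}=\int_\cC\langle\beta(-s),K_{ki}(s)\rangle$ are independent of $s$, and
\begin{equation}\label{moment}
|m_{ki}|\le C_{ki}\,s^{(b-\gamma-\mu_k-2i)/2}.
\end{equation}
If all moments vanish, then $\beta=0$. In particular, an ancient solution with $b=0$ is zero.
\end{lemma}

\begin{proof}
Differentiate in $s$ and integrate by parts. The boundary terms at the vertex are $O(r^{5+\mu_k-\gamma})$, and they tend to zero because $\gamma<3$. The bound \eqref{moment} follows by scaling.

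For fixed $k$ and $s$, the $K_{ki}$ span the products of $r^{\mu_k}e^{-r^2/4s}e_k$ with polynomials in $r^2$. Suppose that all moments vanish, and let $u_k(r)$ be the $e_k$-component of $\beta(-s)$. Then the analytic function $z\mapsto\int_0^\infty u_kr^{\mu_k+6}e^{-zr^2}dr$ vanishes to infinite order at $z=1/4s$. Hence $u_k=0$. If $b=0$, every exponent in \eqref{moment} is negative because $\gamma>2$, and we let $s\to\infty$.
\end{proof}

\begin{lemma}\label{bubble}
Let $\beta$ be a $2$-form solving $(\partial_t+\Delta)\beta=0$ on $(N,\varphi^1)\times(-\infty,0]$. If $|\beta|\le C(1+r)^{-\gamma}$, then $\beta=0$.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla^i\partial_t^k\beta|\lesssim(1+r)^{-\gamma-i-2k}$. Since $\gamma>\frac52$, this justifies the integrations by parts below. The energy $\|d\beta\|_{L^2}^2+\|d^*\beta\|_{L^2}^2$ is bounded and has derivative $-2\|\partial_t\beta\|_{L^2}^2$. So $\|\partial_t\beta\|^2_{L^2}$ is integrable on $(-\infty,0]$. It is also nonincreasing, hence zero. Thus $\Delta\beta=0$, and then $d\beta=d^*\beta=0$.

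Since $H^2(N)=0$, we can write $\beta=d\alpha$. Let $\Sigma_\varrho=\{r=\varrho\}$ and
\[
e(\varrho):=\int_{r\le\varrho}|\beta|^2=\int_{\Sigma_\varrho}\alpha\wedge*\beta .
\]
As $H^1(\Sigma)=0$ and $d{*}\beta=0$, we may replace $\alpha$ in the last integral by the coexact primitive of $\beta|_{\Sigma_\varrho}$. For large $\varrho$, the Ricci curvature of $\Sigma_\varrho$ is at least $4\varrho^{-2}$. By Bochner's formula, this primitive has $L^2$ norm at most $\frac\varrho2\|\beta\|_{L^2(\Sigma_\varrho)}$. Hence $e\le(\frac12+o(1))\varrho\,e'$. If $\beta\ne0$, then $e\ge\varrho^{2-o(1)}$. This contradicts $e\lesssim\varrho^{7-2\gamma}=\varrho^{3/2}$.
\end{proof}

\subsection{The linear estimate}
Choose an exponent $a$ with
\[
6j-2+2j\gamma<a<12j-5+\gamma,\qquad a-\gamma\ne\mu_k+2i\quad\text{for all }k,i .
\]
This is possible because the interval has length $(3-\gamma)(2j-1)>0$ and the excluded set is discrete. Our weight is $\varpi=\rho^a\ell^{-\gamma}$. By \eqref{scales} and Lemma~\ref{approx},
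\begin{equation}\label{weight}
\varpi\lesssim\rho^{6j-2},\qquad E=O(\varpi\ell^{-2}).
\end{equation}

We work on $J=[-t_0,-t_1]$, where $0<t_1\le t_0/2$, with the metric of $\Phi(t)$. No constant will depend on $t_1$. For $z=(x,t)$ consider the cylinder $B(x,c\ell(z))\times(J\cap[t-c^2\ell(z)^2,t])$, with $c$ small and fixed. On it, $\rho$ and $\ell$ vary by bounded factors, and the geometry is uniformly bounded after rescaling by $\ell(z)^{-1}$. Let $|u|_{k,z}$ be the parabolic H\"older norm of order $k+\frac12$ on this cylinder, as in \cite{LSU}, with derivatives and difference quotients made dimensionless by powers of $\ell(z)$. Put
\[
\|\beta\|=\sup_z\varpi^{-1}|\beta|_{2,z},\qquad\|f\|'=\sup_z\ell^2\varpi^{-1}|f|_{0,z}.
\]

Let $\cS$ be the finite set of pairs $(k,i)$ with $\mu_k+2i<a-\gamma$. The forms $K_{ki}(1)$, $(k,i)\in\cS$, are linearly independent. So there is a space $U_1$ of smooth compactly supported $2$-forms on $\cC$ whose $L^2$ pairing with their span is perfect. Let $U_S$ be the image of $U_1$ under dilation by $\sqrt S$. It pairs perfectly with the $K_{ki}(S)$, $(k,i)\in\cS$. For small $t_0$ we regard $U_{t_0}$ as a space of forms on $M$, supported where $r\approx\sqrt{t_0}$.

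Let $\mathcal B$ be the Banach space of $2$-forms on $M\times J$ with $\|\beta\|<\infty$ and
\begin{gather}
\beta(-t_0)\in U_{t_0},\label{initial}\\
\int_{\{\lambda(-t_1)\le r\le r_0\}}\langle\beta(-t_1),K_{ki}(t_1)\rangle=0\qquad\text{for all }(k,i)\in\cS .\label{terminal}
\end{gather}
The integral in \eqref{terminal} is taken in the cone metric.

\begin{proposition}\label{linear}
Let $L\beta=\partial_t\beta+\Delta_\Phi\beta+A*d\beta$, where $A=O(\rho^{6j-2}\ell^{-2})$ is a fixed tensor. For small $t_0$, and each $f$ with $\|f\|'<\infty$, there is a unique $\beta\in\mathcal B$ with $L\beta=f$. It satisfies $\|\beta\|\le C\|f\|'$.
\end{proposition}

\begin{proof}
It suffices to prove $\|\beta\|\le C\|L\beta\|'$ on $\mathcal B$. Indeed, the Cauchy problem on $M$ is uniquely solvable. Condition \eqref{terminal} is then a square linear system for the initial value in $U_{t_0}$, and the estimate shows that this system is nonsingular.

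On $U_{t_0}$ the weighted H\"older and supremum norms are uniformly equivalent, by scaling and finite dimensionality. So Schauder estimates on the rescaled cylinders give
\[
\|\beta\|\lesssim\sup|\beta|/\varpi+\|L\beta\|' .
\]
If the proposition fails, there is thus a sequence with $t_0\to0$, $\|L\beta\|'\to0$, $\|\beta\|\le C$ and $\sup|\beta|/\varpi=1$. Let the supremum be attained at $z_n=(x_n,t_n)$, and let $\rho_n,\ell_n$ be the values of $\rho,\ell$ there. We pass to subsequences freely. The bound on $\partial_t\beta$ shows that
\begin{equation}\label{short}
\text{if }\beta(x_n,-t_0)=0,\text{ then }(t_n+t_0)/\ell_n^2\text{ is bounded below}.
\end{equation}
Note also that $\ell A=O(\rho^{4j-2})$. So the term involving $A$ disappears in any blow-up limit with $\rho_n\to0$.

\emph{Case 1: $t_0/\rho_n^2\to0$.} Then $\ell_n\approx r(x_n)\approx\rho_n\gg\sqrt{t_0}$, so $x_n$ lies outside the support of the initial value. This contradicts \eqref{short}. In the remaining cases $\rho_n^2\lesssim t_0\to0$.

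\emph{Case 2: $\ell_n/\rho_n\to0$.} Then $\ell_n^2\ll|t_n|\le t_0$. Translate $t_n$ to zero, rescale lengths by $\ell_n^{-1}$, and normalize the size of $\beta$ at $z_n$. On bounded rescaled regions, $\rho/\rho_n\to1$ and $\lambda(t)/\lambda(t_n)\to1$, and the initial value eventually vanishes. By Lemma~\ref{approx}, the backgrounds converge to a static Bryant--Salamon structure if $\lambda(t_n)/\ell_n$ is bounded below, and to the cone if this ratio tends to zero. By \eqref{short}, we get a nonzero limit solving $(\partial_t+\Delta)\beta=0$. If its time interval is finite, then it has zero initial value, and we extend it backwards by zero. So it is an ancient solution, bounded by $C(1+r)^{-\gamma}$ on $N$ or by $Cr^{-\gamma}$ on $\cC$. This contradicts Lemma~\ref{bubble} or Lemma~\ref{cone}.

\emph{Case 3: $\ell_n/\rho_n$ is bounded below.} Then $r(x_n)\approx\rho_n$, because $\lambda\le\rho^{2j}$. Rescale lengths by $\rho_n^{-1}$, without translating time, and let
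\[
t_0/\rho_n^2\to S_0\in(0,\infty],\qquad t_1/\rho_n^2\to S_1\in[0,1],\qquad S_1\le S_0/2 .
\]
The backgrounds converge to the cone. After normalization, we obtain a solution on $\cC$ for $S_1<s<S_0$ which satisfies the hypothesis of Lemma~\ref{cone} with $b=a$. The bound on $\partial_t\beta$ makes the convergence locally uniform up to each finite endpoint, including $s=0$. So the limit is nonzero.

Its moments with $(k,i)\in\cS$ vanish. If $S_1>0$, this follows from \eqref{terminal} and dominated convergence. If $S_1=0$, it follows from \eqref{moment} as $s\to0$. Now if $S_0=\infty$, the other moments vanish by \eqref{moment} as $s\to\infty$, thanks to the choice of $a$. If $S_0<\infty$, the initial value lies in $U_{S_0}$ and has vanishing moments in $\cS$. It is therefore zero, and again all moments vanish. This contradicts Lemma~\ref{cone}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
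Define $V_0$ by $V_0\lrcorner\Phi=\pi_7\xi$. For a $2$-form $\beta$ put $\eta=d\beta$ and $\varphi=\Phi+\eta$. Let $\alpha(\eta)$ and $V_1(\eta)$ be as in Lemma~\ref{lin}, and put $V=V_0+V_1$. Consider the equation
\begin{equation}\label{potential}
\partial_t\beta=\tau(\varphi)+V\lrcorner\varphi-\xi-d\big(2\alpha+d^*_\Phi\beta\big).
\end{equation}
Applying $d$ gives
\begin{equation}\label{gauged}
\partial_t\varphi=\Delta_\varphi\varphi+\mathcal L_V\varphi .
\end{equation}

At $\beta=0$, the right side of \eqref{potential} is $E$. By Lemma~\ref{lin}, its linearization there is $-\Delta_\Phi\beta+\tau(\Phi)*\eta+V_0\lrcorner\eta$. Moreover, $\tau(\Phi+\eta)$ is linear in $\nabla\Phi+\nabla\eta$, with coefficients depending smoothly on $\eta$. So \eqref{potential} has the form
\[
L\beta=E+Q(\beta),\qquad Q(\beta)=F_1(\eta)*\nabla\eta+F_2(\eta)*\tau(\Phi)*\eta .
\]
Here $L$ is as in Proposition~\ref{linear}, by Lemma~\ref{approx}, and $F_1,F_2$ are universal smooth functions vanishing at $\eta=0$.

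We claim that
\begin{equation}\label{smallness}
\sup_z|d\beta|_{0,z}\le\epsilon(t_0)\|\beta\|\quad\text{for }\beta\in\mathcal B,\qquad\text{where }\epsilon(t_0)\to0\text{ as }t_0\to0 .
\end{equation}
Fix $\delta>0$. Where $\rho\le\delta$, we have $|d\beta|_{0,z}\lesssim\varpi\ell^{-1}\|\beta\|\lesssim\delta^2\|\beta\|$, by \eqref{weight} and \eqref{scales}. Where $\rho\ge\delta$ and $t_0$ is small, the cylinder at $z$ reaches the initial time, and $d\beta$ vanishes on its initial slice. On this cylinder $d\beta$ is Lipschitz in space and $\frac12$-H\"older in time, with constant $C(\delta)\|\beta\|$. Interpolation gives $|d\beta|_{0,z}\le C(\delta)t_0^{1/4}\|\beta\|$. This proves \eqref{smallness}.

On any fixed ball in $\mathcal B$, and for small $t_0$, it follows that $\Phi+d\beta$ is positive and
\[
\|Q(\beta)-Q(\tilde\beta)\|'\le C\epsilon(t_0)\big(\|\beta\|+\|\tilde\beta\|\big)\|\beta-\tilde\beta\| .
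\]
By \eqref{weight}, $\|E\|'\le C$. So $\beta\mapsto L^{-1}(E+Q(\beta))$ is a contraction of a ball in $\mathcal B$ whose radius is independent of $t_0$ and $t_1$, provided $t_0$ is small. Fix such a $t_0$ and let $t_1\to0$. A subsequence of the fixed points converges to a solution of \eqref{potential} on $M\times[-t_0,0)$ with $\|\beta\|\le C$ and $\beta(-t_0)\in U_{t_0}$.

By \eqref{smallness}, equation \eqref{potential} is a uniformly parabolic quasilinear system along this solution. Its initial value is smooth, with scale-invariant bounds. So $\beta$ is smooth, and repeated Schauder estimates on the rescaled cylinders give $|\nabla^i\beta|\le C_i\varpi\ell^{-i}$ for all $i$. By \eqref{weight},
\begin{equation}\label{eta}
|\nabla^i(\varphi-\Phi)|\le C_i\,\rho^{6j-2}\ell^{-1-i}.
\end{equation}
Combining this with Lemma~\ref{approx}, \eqref{basic} and \eqref{scales}, we find that $\varphi$ satisfies
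\begin{align*}
|\tau|&\lesssim\rho^{6j-2}\ell^{-2}\lesssim\rho^{2j-2}\lesssim1,\\
|\Ric|&\lesssim\rho^{6j-2}\ell^{-3}+1\lesssim\min\{\rho^{-2},\ell^{-1/j}\},\\
|\Rm|&\lesssim\ell^{-2}\le s^{-2j}.
\end{align*}
The first line is (a). The second gives (c), because $\rho^2\ge s$ and the set $\{\ell\le h\}$ has volume at most $Ch^7$.

By Lemma~\ref{approx} and \eqref{eta}, the structure $\varphi$, rescaled by $\lambda^{-1}$ about a point of $X$, converges smoothly to $\varphi^1$ on compact subsets of $N$. This is (d). Since $\varphi^1$ is not flat, it also gives the lower bound in (b), and the third line gives the upper bound.

Finally, $V$ is smooth on $M\times[-t_0,0)$, so $-V$ generates diffeomorphisms $f_t$ of $M$ with $f_{-t_0}=\mathrm{id}$. By \eqref{gauged}, $f_t^*\varphi(t)$ solves \eqref{flow}. It lies in $[\bar\varphi]$, and properties (a)--(d) are invariant under diffeomorphisms. Translating time by $T=t_0$ completes the proof. \qed

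\begin{thebibliography}{99}
\bibitem{AB} M. Atiyah and J. Berndt, \emph{Projective planes, Severi varieties and spheres}, Surv. Differ. Geom. 8 (2003), 1--27.
\bibitem{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017), 1366--1401.
\bibitem{Br} R. Bryant, \emph{Some remarks on $G_2$-structures}, Proc. G\"okova Geometry-Topology Conf. 2005, 75--109.
\bibitem{BS} R. Bryant and S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. 58 (1989), 829--850.
\bibitem{BX} R. Bryant and F. Xu, \emph{Laplacian flow for closed $G_2$-structures: short time behavior}, arXiv:1101.2004.
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.
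\bibitem{Ch} G. Chen, \emph{Shi-type estimates and finite-time singularities of flows of $G_2$ structures}, Q. J. Math. 69 (2018), 779--797.
\bibitem{CS} R. Cleyton and A. Swann, \emph{Cohomogeneity-one $G_2$-structures}, J. Geom. Phys. 44 (2002), 202--220.
\bibitem{DS} S. Dwivedi and C. Suan, \emph{Local curvature and torsion estimates for Ricci-harmonic $G_2$-flows}, arXiv:2612.43283.
\bibitem{FY} J. Fine and C. Yao, \emph{Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow, and extension assuming bounded scalar curvature}, Duke Math. J. 167 (2018), 3533--3589.
\bibitem{HN} M. Haskins and J. Nordstr\"om, \emph{Cohomogeneity-one solitons in Laplacian flow: local, smoothly-closing and steady solitons}, arXiv:2112.09095.
\bibitem{HY} W. He and L. Yan, \emph{Pseudolocality of $G_2$-Laplacian flow}, arXiv:2610.38408; \emph{Backward pseudolocality of $G_2$-Laplacian flow}, arXiv:2610.38418.
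\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021), 255--343.
\bibitem{KMW} B. Kotschwar, O. Munteanu and J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. 271 (2016), 2604--2630.
\bibitem{Ku} N. Kuiper, \emph{The quotient space of $\mathbb{CP}(2)$ by complex conjugation is the 4-sphere}, Math. Ann. 208 (1974), 175--177.
\bibitem{LSU} O. Ladyzhenskaya, V. Solonnikov and N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem{Li} Y. Li, \emph{Local curvature estimates for the Laplacian flow}, arXiv:1805.06231.
\bibitem{LW} J. Lotay and Y. Wei, \emph{Laplacian flow for closed $G_2$ structures: Shi-type estimates, uniqueness and compactness}, Geom. Funct. Anal. 27 (2017), 165--233.
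\bibitem{OA} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint (2026), github.com/openai/math.
\bibitem{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.
\bibitem{St1} M. Stolarski, \emph{Curvature blow-up in doubly-warped product metrics evolving by Ricci flow}, Mem. Amer. Math. Soc. 295 (2024).
\bibitem{St2} M. Stolarski, \emph{Existence of mean curvature flow singularities with bounded mean curvature}, Duke Math. J. 172 (2023), 1235--1292.
\bibitem{Ve} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 595--628.
\bibitem{Wa} B. Wang, \emph{On the conditions to extend Ricci flow (II)}, Int. Math. Res. Not. (2012), 3192--3223.
\end{thebibliography}
\end{document}
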